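\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\res}{\mathrm{res}}
\DeclareMathOperator{\CLE}{CLE}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

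\title[Random walk and the intrinsic metric on critical FK clusters]{The scaling limit of random walk and the intrinsic metric on planar critical FK clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical random-cluster model on $\Z^2$ with cluster weight $q\in[1,4)$. We prove that convergence of its interfaces to the conformal loop ensemble implies convergence of the chemical distance, the effective resistance, the counting measure and the simple random walk on its clusters. The limits are functions of the loop ensemble. In particular, the shortest-path exponent and the resistance exponent exist. Interface convergence is due to Kemppainen and Smirnov for the FK-Ising model, and is the main result of a recent OpenAI preprint for all $q\in[1,4)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm}

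\section{Introduction}

\subsection{Overview}

The random-cluster (FK) model weights a bond percolation configuration by a factor $q$ for each cluster. It is Bernoulli percolation for $q=1$, and it represents the Ising model for $q=2$ and the three-state Potts model for $q=3$. We work on $\Z^2$, with $q\in[1,4)$, at the critical edge parameter $\sqrt q/(1+\sqrt q)$. The cluster boundaries are then described by the conformal loop ensemble $\CLE_\kappa$ with $\kappa=4\pi/\arccos(-\sqrt q/2)\in(4,6]$.

Convergence of the boundaries does not directly control the number of steps needed to cross a cluster, or the time a random walk takes to do so. \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently obtained the scaling limits of these quantities for critical site percolation on the triangular lattice. For FK clusters the problem has remained open, even for $q=2$ and even at the level of exponents. We solve it here.

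We start from the idea behind the a priori estimate of \cite{DMMY}. Distances are normalized by a quantile of the distance across a piece of cluster with two terminals. A second moment count of pivotal boxes then shows that many small pieces occur in series inside a large one. In \cite{DMMY} this count is the first step towards tightness. We use it for tightness and also for the uniqueness of the limit.

\subsection{Related work}

\subsubsection{Percolation}
Kesten \cite{Kes} proved that random walk on the planar incipient infinite cluster is subdiffusive. Aizenman and Burchard \cite{AB} and Damron, Hanson and Sosoe \cite{DHS} gave lower and upper bounds on the chemical distance, whose exponent is the subject of \cite[Problem~3.3]{Sch}. The closest work to ours is \cite{DMMY}. Its proofs use spatial independence and the BK inequality, neither of which is available for $q>1$.

\subsubsection{Random-cluster models}
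Deng, Zhang, Garoni, Sokal and Sportiello \cite{DZGSS} studied the shortest-path exponent numerically. Reeves \cite{Ree} proved a non-trivial upper bound on the chemical distance. The counting measure on clusters was shown to converge by Garban, Pete and Schramm \cite{GPS} for percolation, and by Camia, Conijn and Kiss \cite{CCK} for $q=2$. We rely on the crossing theory of \cite{DST,DMT,DM}.

\subsubsection{Continuum constructions}
Building on \cite{AMY}, Miller and Yuan constructed a geodesic metric \cite{MY1} and a Brownian motion \cite{MY2} on the $\CLE_\kappa$ gasket for $\kappa\in(4,8)$. They conjectured in \cite{MY2} that random walk on lattice models converging to $\CLE_\kappa$ converges to this Brownian motion.

\subsection{Main results}

Let $\omega$ be sampled from the critical infinite-volume measure $\P$. Its primal and dual clusters are separated by loops. We mark each loop by the type of the cluster immediately inside it. Our only input on conformal invariance is the following statement.
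\begin{itemize}
\item[$(\mathrm L_q)$] The loops of $n^{-1}\omega$ converge in law to the whole-plane nested $\CLE_\kappa$, denoted by $\Gamma$.
\end{itemize}
This means that, in some coupling, almost surely for every $\eps>0$ and all large $n$, the loops of diameter at least $\eps$ in $[-1/\eps,1/\eps]^2$ are matched one to one within uniform distance $\eps$, up to parametrization. Distinct loops of $\Gamma$ have distinct non-empty interiors, so the matching eventually respects nesting. Marks alternate under nesting and the model is self-dual. Hence the marks converge too, and are given in the limit by one fair coin, which we include in $\Gamma$.

For $q=2$, convergence in bounded domains is proved in \cite{KS1,KS2}. Statement $(\mathrm L_2)$ follows by letting the domain grow, using mixing and \cite{MWW}. For all $q\in[1,4)$, $(\mathrm L_q)$ is a result of the preprint \cite{OAI}.

Let $D$ be either the graph distance $D^\geo$ or the effective resistance $D^\res$ in $\omega$. Put
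\[
\fq_n=\E\Big[\max_{\cC\subset[-n,n]^2}\diam_D(\cC)\Big],\qquad \fm_n=\E\Big[\max_{\cC\subset[-n,n]^2}|\cC|\Big],
\]
where $\cC$ ranges over clusters of $\omega$ and $n\ge1$ is real. We write $\fq_n^\geo$ or $\fq_n^\res$ when the choice matters. Fix a coupling as above. For a loop $\ell\in\Gamma$ marked primal, let $\cC_n^\ell$ be the cluster immediately inside the matching discrete loop. Equip it with the metric $d_n=D/\fq_n$, the measure $\mu_n$ giving mass $1/\fm_n$ to each vertex, and the map $\pi_n(v)=v/n$.

\begin{thm}\label{thm:main}
Let $q\in[1,4)$ satisfy $(\mathrm L_q)$ and let $D\in\{D^\geo,D^\res\}$. For every $\ell$ as above,
\[
(\cC_n^\ell,d_n,\mu_n,\pi_n)\longrightarrow(\cX^\ell,d,\mu,\pi)
\]
in probability in the Gromov--Hausdorff--Prokhorov-function topology. The limit is a measurable function of $(\Gamma,\ell)$. The space $(\cX^\ell,d)$ is compact, $\pi$ is continuous, and $\mu$ has full support.
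\end{thm}

\begin{cor}\label{cor:exponent}
In the setting of Theorem~\ref{thm:main} there is $\beta=\beta(q,D)>0$ such that $\fq_{\lambda n}/\fq_n\to\lambda^\beta$ for every $\lambda>0$. In particular $\fq_n=n^{\beta+o(1)}$. If $S_n$ is the $D$-distance between $0$ and $\partial[-n,n]^2$, then for all $\eps,\alpha>0$,
\[
\P\big[S_n\notin[n^{\beta-\eps},n^{\beta+\eps}]\ \big|\ S_n<\infty\big]=O(n^{-\alpha}).
\]
\end{cor}

\begin{thm}\label{thm:walk}
Take $D=D^\res$, and a coupling in which the convergence of Theorem~\ref{thm:main} is almost sure. Let $X^n$ be the random walk on $\cC_n^\ell$ that crosses each open edge at rate $\fm_n\fq_n^\res$. Suppose that its starting point converges to $o\in\cX^\ell$. Then, almost surely, the quenched law of $\pi_n(X^n)$ converges to that of $\pi(X)$ for the local uniform topology. Here $X$ is the $\mu$-symmetric diffusion associated with the resistance metric $d$, started from $o$.
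\end{thm}

\subsection{Discussion}

\subsubsection*{Use of loop convergence}
Sections~\ref{sec:beads} and~\ref{sec:tight} do not use $(\mathrm L_q)$. Thus tightness, non-degeneracy and moment bounds of all orders hold for every $q\in[1,4)$ independently of \cite{OAI}. The restriction $q<4$ enters through (P1) and (P3) below.

\subsubsection*{Relation to the continuum constructions}
We construct the limits from the lattice and do not use \cite{AMY,MY1,MY2}. We expect them to be the objects defined there, but we do not prove this identification. The part of the conjecture in \cite{MY2} proved here is that the walk converges to a diffusion determined by the $\CLE_\kappa$.

\subsection*{Outline}
Section~\ref{sec:prelim} collects the known results we use and Section~\ref{sec:outline} explains the strategy. Section~\ref{sec:beads} studies two-terminal pieces. We prove tightness in Section~\ref{sec:tight} and uniqueness in Section~\ref{sec:unique}. Section~\ref{sec:measure} treats the measure and the walk, and Section~\ref{sec:exponents} the exponents.

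\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We use the sup norm on $\R^2$. Let $B(z,r)=z+[-r,r]^2$, and let $A(z;r,R)$ be the closed annulus between $B(z,r)$ and $B(z,R)$. Radii and centers are rounded to integers without comment. The clusters of a set $G$ are the components of $\omega\cap G$. A \emph{defect} of a path on the dual lattice is an open edge that it crosses. A dual path has no defects unless we say otherwise. We write $\|\cdot\|_\alpha$ for the $L^\alpha(\P)$ norm. Constants $c,C$ never depend on the scale.

\subsection{Flows}
Let $p=1$ if $D=D^\geo$ and $p=2$ if $D=D^\res$. A flow $\theta$ is an antisymmetric function on oriented open edges. Its \emph{sources} are the vertices with non-zero divergence, and its energy is $\cE(\theta)=\sum_e|\theta(e)|^p$. The distance $D_G(x,y)$ is the least energy of a unit flow from $x$ to $y$ in $\omega\cap G$. The same definition applies to sets.

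Cancelling directed cycles does not increase any $|\theta(e)|$. An acyclic flow is a positive combination of simple paths between sources, and $|\theta(e)|$ is the total weight of the paths using $e$. Put $\|\theta\|=\cE(\theta)^{1/p}$ and let $\|\cdot\|_*$ be the dual norm. On a finite graph, linear duality gives
\begin{equation}\label{eq:duality}
\inf\{\|\theta\|:\operatorname{div}\theta=j\}=\sup\Big\{\sum_v j(v)f(v):\|\nabla f\|_*\le1\Big\}.
\end{equation}

\subsection{Crossing and arm estimates}
We use the FKG inequality, the domain Markov property and self-duality freely \cite{Gri}. Let $\pi_1(r,R)$ be the probability of an open crossing of $A(0;r,R)$, and put $\pi_1(R)=\pi_1(1,R)$. For $k=4,6$, let $\pi_k(r,R)$ be the probability of $k$ alternating arms.

\begin{itemize}
\item[(P1)] \cite[Theorem~1.2]{DMT} Consider a discrete quad with arbitrary boundary conditions. If the extremal distance between two opposite arcs is at most $M$, they are connected with probability at least $c(M)>0$. If it is at least $1/M$, they are connected with probability at most $1-c(M)$.

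\item[(P2)] \cite{DST}, \cite[Section~2]{DM} Conditioning on the edges outside $B(z,2r)$ changes the probability of any event determined by $B(z,r)$ by at most a constant factor.

\item[(P3)] \cite[Section~6]{DMT} Arm probabilities are quasi-multiplicative. Requiring the arms to be well separated and to land in prescribed arcs costs a constant factor. There is $\eta\in(0,1)$ such that
\[
N(r,R):=(R/r)^2\pi_4(r,R)\ge c(R/r)^\eta,\qquad \pi_6(r,R)\le C(r/R)^{2+\eta}.
\]

\item[(P4)] \cite[Section~3.1]{DM} For $R\ge2r$, explore the interfaces from $\partial B(z,R)$ until they return to it or hit $B(z,r)$. If some hit $B(z,r)$, the unexplored component containing that box is the \emph{inner flower domain}. It is bounded by alternating open and dual paths, called \emph{petals}. It is \emph{$\xi$-separated} if the endpoints of the petals are $\xi r$ apart. For each $\eps>0$ there is $\xi>0$ such that, with probability at least $1-\eps$, it is $\xi$-separated or does not exist. The same holds for the \emph{outer flower domain}, explored from $B(z,r)$ to $\partial B(z,2r)$.
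\end{itemize}

By (P1), the number of clusters crossing an annulus of fixed aspect ratio has uniformly exponential tails. By FKG and self-duality $\pi_1^2\ge c\pi_4$, so
\begin{equation}\label{eq:onearm}
\pi_1(r,R)\ge c(r/R)^{1-\eta/2}.
\end{equation}

Suppose that an event $E$ is increasing in the edges of a set $T$. Let $F$ be an increasing event on $T$ with probability at least $c$ under all boundary conditions. Conditioning outside $T$ and applying FKG gives $\P[E\cap F]\ge c\P[E]$. The same holds for decreasing events. With (P1), this lets us extend finitely many arms or petals along disjoint corridors of fixed shape at a constant cost. For a petal, the corridor begins with the region between the petal and its arc of the box, and separation bounds the extremal distance. We call this procedure \emph{gluing}.

\begin{lem}\label{lem:menger}
For a rectangle of fixed aspect ratio and $\eps>0$ there is $M$ such that, with probability at least $1-\eps$, it has a horizontal dual crossing with at most $M$ defects.
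\end{lem}
\begin{proof}
Explore vertex-disjoint vertical open crossings from left to right. After each one, the extremal distance between the top and bottom of the remaining region is bounded below. By (P1), there is no further crossing with conditional probability at least $c$. So the maximal number of disjoint crossings has an exponential tail. Menger's theorem gives a vertex cut of that size, and hence an edge cut at most four times larger.
\end{proof}

\subsection{Resistance metrics and processes}
Convergence in Theorem~\ref{thm:main} means that, after isometric embedding in a common space, the sets converge in the Hausdorff sense, the measures converge weakly, and $\pi_n(v_n)\to\pi(v)$ whenever $v_n\to v$.

We use Croydon's theorem \cite[Theorems~1.2 and~7.1]{Cro}. Suppose that compact resistance metric spaces with finite measures of full support converge in this sense to another such space, and that the starting points converge. Then the associated processes, and their images, converge in law in the Skorokhod topology.

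\section{Outline of the proof}\label{sec:outline}

A \emph{bead} is a piece of cluster attached to the rest by two edges. Proposition~\ref{prop:count} is our version of the pivotal count of \cite[Section~5.1]{DMMY}. It says that if beads of size $s$ have some property with probability $u$, then a bead of size $r$ often contains $cuN(s,r)$ of them in series. We also show that any property of beads with probability bounded below is met, with high probability, by \emph{every} open crossing of an annulus.

For tightness, we cut the cluster into cells along beads. Each relevant cell can be made part of a bead at bounded cost, which bounds macroscopic distances in probability. As in \cite[Section~6.1]{DMMY}, a very large distance requires two separate bad places. This gives a reverse H\"older inequality, and an induction on scales then bounds all moments.

For uniqueness, we compare two sequences of configurations with the same limiting loops. Following the scheme of \cite{GM,MY1,MY2}, we show that their energies are comparable and then improve the best constant. The improvement needs beads that are long in one configuration and not too long in the other, although we have no joint independence for the two. We find them by counting. The moment bounds provide thresholds for which the long beads of the first configuration outnumber the too-long beads of the second.

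\section{Beads}\label{sec:beads}

\subsection{Definition}
Let $s\ge s_0$, where $s_0$ is a large constant. In coordinates centered at $z$ with unit $s$, let $\cB(z,s)$ be the event that the following paths exist.
\begin{itemize}
\item[(B1)] An open horizontal crossing of $[-10,10]\times[-1,1]$.
\item[(B2)] Dual horizontal crossings of $[-10,10]\times[5,6]$ and $[-10,10]\times[-6,-5]$.
\item[(B3)] Dual vertical crossings of $[-1,1]\times[2,7]$ and $[-1,1]\times[-7,-2]$.
\item[(B4)] Dual vertical crossings, with one defect each, of $[-6,-5]\times[-7,7]$ and $[5,6]\times[-7,7]$.
\end{itemize}
For $\tau\in[0,1/4]$, define the larger event $\cB^\tau(z,s)$ by shortening each rectangle by $\tau$ at both ends and widening it by $\tau$ on both sides. On this event we call $(z,s)$ a \emph{bead}. Any edge that can serve as a defect in (B4) is a \emph{gate}.

Fix a left gate $e_-$ and a right gate $e_+$. The paths in (B2) and (B4) contain a dual circuit in $B(z,7s)$ that surrounds $B(z,4s)$ and whose only defects are $e_\pm$. We call it the \emph{shield}. The \emph{body} consists of $e_\pm$ and the open cluster inside the shield that joins them. By (B3), every path from $e_-$ to $e_+$ in the body meets $B(z,3s)$.

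Hence the following are equivalent for a simple open path with endpoints outside $B(z,7s)$: it meets $B(z,4s)$; it uses some gate; it uses all gates. We then say that it \emph{traverses} the bead.

Let $W^\tau(z,s)$ be the distance in the body between the outer endpoints of $e_-$ and $e_+$, maximized over the choice of gates. Set $W^\tau=0$ off $\cB^\tau$, and $W=W^0$.

A \emph{bead event} at scale $s$ is an event $H=\cB^\tau(0,s)\cap G$ with $G$ determined by $B(0,8s)$. We call $(z,s)$ an $H$-bead if the translate of $H$ by $z$ occurs. Outside $B(0,8s)$, a bead event is increasing in the edges of height at most $2s$ in absolute value, and decreasing in the others. So the crossings in (B1) and (B2) can be extended by gluing.

\subsection{A priori estimate}
A bead $(z,s)$ with $z\in100s\Z^2\cap B(0,r/2)$ is a \emph{link} of $(0,r)$ if its upper and lower crossings in (B2) are dual-connected, within $Q_r=[-r,r]\times[-7r,7r]$, to the top and bottom of $Q_r$ respectively. Links of $(w,r)$ are defined by translation.

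Each gate of a link is the only defect of some dual vertical crossing of $Q_r$. Thus a path traversing a bead traverses all its links, and
\begin{equation}\label{eq:series}
W(0,r)\ge\sum_{\text{links }(z,s)}W^\tau(z,s)\qquad\text{on }\cB(0,r).
\end{equation}
If $Q_r$ has an open horizontal crossing, each link has four alternating arms across $A(z;20s,r/2)$.

\begin{prop}\label{prop:count}
There are $c_0,C_0>0$ with the following property. Let $H$ be a bead event at scale $s$ with $\P[H]\ge u$. Suppose that $r\ge C_0s$ and $uN(s,r)\ge1$. Then, with probability at least $c_0$, the event $\cB(0,r)$ occurs and at least $c_0uN(s,r)$ links of $(0,r)$ are $H$-beads.
\end{prop}
\begin{proof}
We may assume $\P[H]=u$.

\textbf{Step 1:} \emph{Second moment.}
For $z\in100s\Z^2\cap B(0,r/4)$, let $I_z$ be the event that (B1) holds for $(0,r)$ and that $(z,s)$ is an $H$-bead and a link. By (P2), (P3) and gluing, $\P[I_z]\asymp u\pi_4(s,r)$. If $|z-z'|=h>0$, then (P2) and quasi-multiplicativity give
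\[
\P[I_z\cap I_{z'}]\le Cu^2\pi_4(s,h)^2\pi_4(h,r)\le Cu^2\pi_4(s,r)\pi_4(s,h).
\]
By (P3), the sum of $N(s,h)$ over dyadic $h\in[s,r]$ is at most $CN(s,r)$. So $T=\sum_z\1_{I_z}$ satisfies $\E T\asymp uN(s,r)$ and $\E T^2\le C(\E T)^2$. Hence $\P[T\ge cuN(s,r)]\ge c$.

\textbf{Step 2:} \emph{Completing the bead.}
Apply Step 1 at scale $r/20$ three times. At the origin use $H$. At the points $(\pm5.5r,0)$ use the event $\cB(0,s_0)$, whose probability is a positive constant. By (P2), the three resulting events occur together with probability at least $c$. Glue their open crossings to one another and extend them to obtain (B1). Extend their dual arms vertically. The central copy gives (B3), and its links become links of $(0,r)$. The outer copies give (B4). Finally add (B2). Each gluing costs a constant factor.
\end{proof}

In particular $\P[\cB(0,r)]\ge c_0$ for $r\ge r_0$. For such $r$ define the quantile
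\[
a_r=\max\{t:\P[W(0,r)\ge t]\ge c_0\}\ge1,
\]
and put $a_r=1$ for $r<r_0$. After enlarging $C_0$, Proposition~\ref{prop:count} and \eqref{eq:series} give
\begin{equation}\label{eq:growth}
a_r\ge c(r/s)^\eta a_s\qquad\text{for }r\ge C_0s.
\end{equation}

\subsection{Cutting an annulus along beads}

Fix a box $B(w,3\rho)$. A \emph{pair} consists of two distinct dual clusters of this box that both cross $A(w;2\rho,3\rho)$. The expected number of pairs is bounded. A pair is \emph{$\delta$-close} if both clusters meet $B(x,\delta\rho)$ for some $x\in B(w,\rho)$. A \emph{contact} is an edge whose dual edge joins the two clusters. A bead \emph{joins} the pair if its gates are contacts.

\begin{prop}\label{prop:touch}
For $u,\eps>0$ there is $\delta>0$ such that the following holds for all large $\rho$. For each $s=2^{-j}\rho\in[\delta\rho,\rho]$, let $H_s$ be a bead event at scale $s$ with probability at least $u$. With probability at least $1-\eps$, every $\delta$-close pair is joined by an $H_s$-bead $(z,s)$ for one of these $s$, with $z\in s\Z^2$ and $B(z,10s)\subset B(w,2\rho)$.
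\end{prop}

The proof inserts a bead at one of many possible places, in such a way that the place can nearly be recovered afterwards.

\begin{proof}
\textbf{Step 1:} \emph{Places for insertion.}
Let $K$ be a large power of $2$, and $s_i=2^{-6}(4K)^{-i}\rho$ for $i\ge1$. Choose $\xi$ in (P4) for the error probability $K^{-3}$. Call $(z,s)$ \emph{irregular} if the inner flower domain of $A(z;20s,20Ks)$ exists and either has at least six petals or is not $\xi$-separated. This has probability at most $CK^{-2-\eta}$.

For $x\in s_k\Z^2$, let $z_i(x)$ be a nearest point of $s_i\Z^2$. Fix $\vartheta>0$ with $(2+\eta)(1-\vartheta)>2$. Let $E_k$ be the event that, for every $x\in s_k\Z^2\cap B(w,2\rho)$, at least $\vartheta k$ of the places $(z_i(x),s_i)$, $i\le k$, are not irregular. By (P2),
\[
\P[E_k^c]\le C(4K)^{2k}\,2^k\,(CK^{-2-\eta})^{(1-\vartheta)k}.
\]
We fix $K$ so that this tends to $0$ as $k\to\infty$.

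Call $(z,s)$ a \emph{frame} for a pair if it is not irregular and both clusters meet $B(z,20s)$. Its flower domain then has four petals, and the two dual petals lie in different clusters of the pair.

\textbf{Step 2:} \emph{Insertion.}
Suppose that $B(z,20Ks)\subset B(w,2\rho)$. Let $\cP$ be a property of a pair that depends only on the configuration and the two clusters outside this box. Let $H$ be a bead event at scale $s$. We claim that
\begin{equation}\label{eq:insert}
\begin{split}
&\E\,\#\{\text{pairs with $\cP$ for which $(z,s)$ is a frame}\}\\
&\qquad\le \frac{C}{\P[H]}\,\E\,\#\{\text{pairs with $\cP$ joined by an $H$-bead at $(z,s)$}\}.
\end{split}
\end{equation}
Condition on the flower domain and its exterior. By (P2) and gluing, with probability at least $c\P[H]$ there is an $H$-bead at $(z,s)$ whose open crossing joins the primal petals and whose crossings (B2) are attached to the two dual petals. The dual petals are disconnected inside the domain in this configuration, as they are in any configuration counted on the left. So the two clusters are the same outside the domain, and \eqref{eq:insert} follows.

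\textbf{Step 3:} \emph{Close pairs have many contacts.}
Fix $L\ge1$, and let $T$ be the set of contacts of a pair in $B(w,3\rho/2)$. At $(z,s_i)$, let $\cP$ state that $T\setminus B(z,20Ks_i)$ is covered by $L$ boxes of radius $s_i$. Apply \eqref{eq:insert} with $H=\cB$, and sum over $i\le k$ and $z\in s_i\Z^2\cap B(w,5\rho/4)$.

Each pair contributes at most $CL^3$ to the right side. Indeed, let $s_j$ be its smallest contributing scale. Then $T$ is covered by $L+1$ boxes of radius $20Ks_j$. A contribution at $(z,s_i)$ gives two points of $T$ in $B(z,7s_i)$ at distance at least $9s_i$. Apart from boundedly many $i$, the scale $s_i$ is therefore comparable to the distance between two of the $L+1$ centers. This leaves $CL^2$ values of $i$, and $CL$ values of $z$ for each.

On $E_k$, an $(s_k/\rho)$-close pair whose set $T$ is covered by $L$ boxes of radius $s_k$ contributes at least $\vartheta k$ to the left side. Such a pair thus exists with probability at most $CL^3/k+\P[E_k^c]$. Taking $k$ large, we find $\delta_1>0$ such that, with probability at least $1-\eps/2$, every $\delta_1$-close pair has $L$ contacts in $B(w,3\rho/2)$ that are $\delta_1\rho$ apart.

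\textbf{Step 4:} \emph{Conclusion.}
Take a much larger $k$. On $E_k$, a pair with $L$ such contacts has at least $L\vartheta k/2$ distinct frames with $z\in B(w,7\rho/4)$. At $(z,s_i)$, now let $\cP$ state that the pair is not joined by any $H_{s_i}$-bead centered in $s_i\Z^2$ whose box lies in $B(w,2\rho)\setminus B(z,20Ks_i)$. Sum \eqref{eq:insert} with $H=H_{s_i}$.

For each $i$, a pair contributes at most $C$ to the right side. A pair joined by none of the required beads has $\cP$ at all its frames. Hence the probability that $E_k$ occurs and such a pair has $L$ separated contacts is at most $C/(uL)$. Choose $L$, then $\delta_1$, then $k$, and let $\delta=\min(\delta_1,s_k/\rho)$.
\end{proof}

\begin{prop}\label{prop:cut}
For $u,\eps>0$ there is $\delta>0$ such that the following holds for all large $r$. For each $s=2^{-j}r\in[\delta r,r/100]$, let $H_s$ be a bead event with probability at least $u$. With probability at least $1-\eps$, every simple open crossing of $A(0;r,2r)$ traverses an $H_s$-bead $(z,s)$ for one of these $s$, with $z\in s\Z^2$ and $B(z,10s)\subset A(0;1.1r,1.9r)$.
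\end{prop}
\begin{proof}
By Lemma~\ref{lem:menger}, with high probability $[-1.8r,1.8r]\times[1.3r,1.7r]$ has a horizontal dual crossing with at most $M$ defects. Starting from $\rho_1=2^{-10}r$, choose dyadic fractions $\rho_1\gg\rho_2\gg\dots\gg\rho_J$ of $r$, where $J=2(M+2)^2+2$. We can do this so that, with high probability, Proposition~\ref{prop:touch} holds in all boxes $B(w,3\rho_j)$ with $w\in\rho_j\Z^2\cap B(0,2r)$, for pairs that are $(2\rho_{j+1}/\rho_j)$-close.

Consider the defects and the two endpoints of the crossing. For some $j<J$, no two of them are at a distance in $[\rho_{j+1},20\rho_j]$. They then form groups of diameter less than $\rho_{j+1}$, at mutual distance more than $20\rho_j$. Shorten the path to remove the groups containing an endpoint.

Treat the other groups in turn, choosing $w$ within $\rho_j/2$ of a point of the group. The parts of the path just before its first defect and just after its last defect lie in dual clusters of $B(w,3\rho_j)$. These clusters coincide or form a close pair. So we can replace the part in between by a path in the box whose only possible defect is a gate of an $H_s$-bead.

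Doing this on all four sides of the annulus gives a dual circuit all of whose defects are such gates. Every open crossing uses one of them.
\end{proof}

\section{Tightness}\label{sec:tight}

Define
\[
Z(z,r)=\max\{D_{B(z,2r)}(x,y):x\text{ and }y\text{ are connected in }B(z,r)\}.
\]

\begin{prop}\label{prop:moments}
For every $\alpha\ge1$ there is $C_\alpha$ such that $\|Z(0,r)\|_\alpha+\|W^\tau(0,r)\|_\alpha\le C_\alpha a_r$ for all $r$ and $\tau$. Moreover,
\begin{equation}\label{eq:doubling}
c(r/s)^\eta\le a_r/a_s\le C(r/s)^2\qquad\text{for }s\le r.
\end{equation}
\end{prop}

\subsection{Macroscopic distances}
Let $Z^+(z,r)$ be $Z(z,r)$ multiplied by one plus the number of clusters of $B(z,r)$ that cross $A(z;r/2,r)$.

\begin{lem}\label{lem:chain}
Let $\gamma$ be a simple open path from $x$ to $y$ with at most $k$ vertices outside $\bigcup_iB(z_i,r_i/2)$. Then the distance from $x$ to $y$ in $\gamma\cup\bigcup_iB(z_i,2r_i)$ is at most $k+\sum_iZ^+(z_i,r_i)$.
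\end{lem}
\begin{proof}
From a vertex in $B(z_i,r_i/2)$, jump to the last vertex of $\gamma$ in the same cluster of $B(z_i,r_i)$. From an uncovered vertex, move one step along $\gamma$. Each cluster is used at most once, and it crosses $A(z_i;r_i/2,r_i)$ unless the jump ends at $y$. Apply the triangle inequality.
\end{proof}

\begin{lem}\label{lem:macro}
Let $\eps>0$ and $\delta\in(0,1/100)$. For all large enough $K$ and all $r\ge1$, with probability at least $1-\eps$,
\[
Z(0,r)\le a_{Kr}+2\max\{Z(w,4\delta r):w\in(\delta r/10)\Z^2\cap B(0,2r)\}.
\]
\end{lem}
\begin{proof}
For bounded $r$ this follows from \eqref{eq:growth}. So let $r$ be large and put $\rho=\delta r$.

\textbf{Step 1:} \emph{Cells.}
Apply Proposition~\ref{prop:cut} with $H_s=\cB$ to all the annuli $A(w;\rho/10,\rho/5)$. With probability at least $1-\eps/2$ we obtain a set of beads cutting all of them, drawn from a deterministic list of size $m=m(\eps,\delta)$. Choose one gate in each bead. The clusters left after deleting these gates are called \emph{cells}. Each cell $Q$ meeting $B(0,r)$ lies in some $B(w_Q,\rho/5)$.

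Let $x,y$ be connected in $B(0,r)$. Erasing loops in the sequence of visited cells gives a simple open path $\gamma$ from $x$ to $y$ that visits each cell in one time interval, and uses chosen gates only between cells. Call a visited cell $Q$ \emph{interior} if the parts of $\gamma$ before and after $Q$ both leave $B(w_Q,4\rho)$.

Consider the last cell for which the earlier part stays in this box, and the first cell for which the later part does. Their vertices are within $\max_wZ(w,4\rho)$ of $x$ and $y$ respectively, and the cells between them are interior. Let $t=a_{Kr}/(4m)$. It suffices to show that, with probability at least $1-\eps/2$, no interior cell $Q$ of any such path has its entrance and exit at $D_Q$-distance more than $t$.

\textbf{Step 2:} \emph{Isolating a cell.}
Suppose this fails. Given such $\gamma$ and $Q$, let $f_1,f_2$ be the entrance and exit gates. Let $T$ be the set of our beads whose box meets $B(w_Q,3\rho)$ and whose chosen gate is not on $\gamma$. There are boundedly many possibilities for $w=w_Q$ and $T$. Fix a choice that occurs with probability at least $c(\eps,\delta)$.

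Let $F$ be the event that $A(z;3s,4s)$ contains a dual circuit for each $(z,s)\in T$. It is decreasing, and has probability at least $c^m$ given the edges outside $\bigcup_TB(z,4s)$. By FKG and Strassen's theorem, we can couple $\omega$ with a configuration $\omega'\le\omega$ that satisfies $F$, agrees with $\omega$ outside these boxes, and has law at most $c^{-m}\P$.

Follow $\gamma$ from $Q$ in both directions until it reaches $\partial B(w,4\rho)$. This subpath traverses no bead of $T$, so it is open in $\omega'$. In $\omega'$, the chosen gates of $T$ lead to dead ends inside their shields. Hence $f_1,f_2$ are bridges of $\omega'\cap B(w,3\rho)$. The piece between them lies in $B(w,\rho/2)$, and the distance across it exceeds $t$. The two other pieces reach $\partial B(w,3\rho)$. The existence of two such bridges therefore has $\P$-probability at least $c(\eps,\delta)$.

\textbf{Step 3:} \emph{Building a bead around it.}
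Explore the outer flower domain from $B(w,\rho)$ to $\partial B(w,2\rho)$, and reveal its complement. By (P4), the event of Step 2 occurs with a $\xi$-separated flower domain with probability at least $c(\eps,\delta)$, for some $\xi=\xi(\eps,\delta)$. The two outer pieces then contain distinct primal petals $P_1,P_2$.

By gluing, continue $P_1$ to the left and $P_2$ to the right. Join all dual petals on one side of $P_1,P_2$ and continue them upwards. Join those on the other side and continue them downwards. Complete a bead at $(w,100\rho)$ as in Step 2 of the proof of Proposition~\ref{prop:count}. Every path across its body uses $f_1$ and $f_2$. Thus $\P[W(w,100\rho)>t]\ge u$ for some $u=u(\eps,\delta)>0$.

For large $K$, Proposition~\ref{prop:count} and \eqref{eq:series} now give $a_{Kr}\ge c_0uN(100\rho,Kr)\,t>4mt$. This is a contradiction.
\end{proof}

\subsection{Moments}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
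We may assume $\alpha\ge4/\eta$. Let $K$ be large, fix $R$, and let $A<\infty$ be the maximum of $\|Z(0,s)\|_\alpha/a_{Ks}$ over $s\le R$. Let $r\le R$. The constants in Steps 1 and 2 do not depend on $K$ or $R$. By \eqref{eq:growth},
\begin{equation}\label{eq:induction}
\|Z(0,s)\|_\alpha\le CA(s/r)^\eta a_{Kr}\qquad\text{for }s\le r/C_0.
\end{equation}

\textbf{Step 1:} \emph{A reverse H\"older inequality.}
For dyadic $s\le r/C_0$, let $Y_s$ be the maximum of $Z^+(z,s)\wedge Z^+(z',s)$ over $z,z'\in s\Z^2\cap B(0,2r)$ with $10s<|z-z'|\le100C_0s$.

Start with the region $B(0,r)$ and the largest such $s$. Cover the current region by boxes $B(z,s/2)$ with $z\in s\Z^2$, and let $z^*$ maximize $Z^+(z,s)$ among them. Keep the boxes with $|z-z^*|>10s$, each of which has $Z^+(z,s)\le Y_s$. Continue at scale $s/2$ with the region $B(z^*,11s)\cap B(0,r)$. Boundedly many boxes are kept at each scale, and boundedly many vertices remain at the end. By Lemma~\ref{lem:chain},
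\[
Z(0,r)\le C+C\sum_sY_s.
\]
By (P2) and H\"older's inequality,
\[
\|Z^+(z,s)\wedge Z^+(z',s)\|_{3\alpha/2}\le C\|Z^+(0,s)\|_{3\alpha/4}\le C\|Z(0,s)\|_\alpha.
\]
There are at most $C(r/s)^2$ pairs $(z,z')$ at scale $s$. So \eqref{eq:induction} gives
\begin{equation}\label{eq:reverse}
\|Z(0,r)\|_{3\alpha/2}\le C+CAa_{Kr}\sum_s(s/r)^{\eta-2/\alpha}\le C(1+A)a_{Kr}.
\end{equation}

\textbf{Step 2:} \emph{Closing the induction.}
Use Lemma~\ref{lem:macro} and \eqref{eq:induction} on the event of that lemma, and H\"older's inequality and \eqref{eq:reverse} on its complement. We obtain
\[
\|Z(0,r)\|_\alpha/a_{Kr}\le1+C\delta^{\eta-2/\alpha}A+C\eps^{1/(3\alpha)}(1+A).
\]
Choose $\delta$ and $\eps$ small, and then $K\ge100C_0$ as in the lemma. Then $A\le2+A/2$. Since $R$ was arbitrary, $\|Z(0,r)\|_\alpha\le4a_{Kr}$ for all $r$.

\textbf{Step 3:} \emph{Removing $K$.}
Fix two gates of a bead $(0,r)$ and let $s\le r/100$. A box $B(z,2s)$ contains at most one of them. So a simple open path in this box between two vertices of the body stays in the body. Lemma~\ref{lem:chain} therefore applies within the body, and gives
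\[
\|W^\tau(0,r)\|_{\alpha/2}\le C(r/s)^2a_{Ks}.
\]
Since $a_r\le\E W(0,r)/c_0$, we get $a_r\le C(r/r')^2a_{r'}$ for all $r'\le C_0r$. With \eqref{eq:growth}, this proves \eqref{eq:doubling}. In particular $a_{Kr}\le Ca_r$, and both moment bounds follow.
\end{proof}

\subsection{Consequences}
An \emph{anchor} is a loop marked dual. Its \emph{rim} is the closed open path that runs along its outer side.

\begin{cor}\label{cor:local}
For $\eps>0$ there is $\delta>0$ such that, for all large $r$, the following hold with probability at least $1-\eps$.
\begin{itemize}
\item[(i)] The distance between the two boundaries of $A(0;r,2r)$ is at least $\delta a_r$.
\item[(ii)] Every cluster of $A(0;r,2r)$ that crosses it has at least $\delta r^2\pi_1(r)$ vertices, and contains the rim of an anchor of diameter at least $\delta r$.
\end{itemize}
\end{cor}
\begin{proof}
For (i), apply Proposition~\ref{prop:cut} with $H_s=\{W(0,s)\ge a_s\}$. There are boundedly many beads, so an acyclic unit flow sends a fixed fraction of its weight through one of them. Now use \eqref{eq:doubling}.

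For (ii), let $H_s$ require $\cB(0,s)$ and the following events. There are open circuits in $A(0;s/2,s)$ and $A(0;s,3s/2)$. They lie in one cluster of $A(0;s/2,3s/2)$, which has at least $cs^2\pi_1(s)$ vertices. There is a dual circuit in $A(0;s/8,s/4)$.

The conditions on open paths have probability at least $c$, by (P1) and a second moment bound using \eqref{eq:onearm}. Like $\cB(0,s)$, they are increasing in the edges of $B(0,3s/2)$. Given the inner open circuit, none of these events depends on the interior of $B(0,s/2)$. Hence $\P[H_s]\ge c$. Consider the outermost dual cluster that surrounds $0$ inside the inner open circuit. Its outer boundary is an anchor whose rim lies in the body. Apply Proposition~\ref{prop:cut}.
\end{proof}

With probability bounded below, some cluster contained in $B(0,n)$ crosses $A(0;n/4,n/2)$. Also, summing the two-point bound $C\pi_1(|x-y|)^2$ and using \eqref{eq:onearm} gives
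\begin{equation}\label{eq:volume}
\E\sum_{\cC\subset B(0,n),\ \diam\cC\le\delta n}|\cC|^2\le C\delta^{\eta}n^4\pi_1(n)^2\qquad\text{for }1/n\le\delta\le2.
\end{equation}
With Proposition~\ref{prop:moments} and Corollary~\ref{cor:local}, this shows that $\fq_n\asymp a_n$ and $\fm_n\asymp n^2\pi_1(n)$. Moreover, for fixed $R$ and large $\alpha$,
\begin{equation}\label{eq:equi}
\big\|\max\{Z(z,2\delta n):z\in\delta n\Z^2\cap B(0,Rn)\}\big\|_\alpha\le C\delta^{\eta/2}\fq_n.
\end{equation}
A macroscopic cluster is covered by the crossing clusters of the boxes in \eqref{eq:equi}, and their number is tight. Corollary~\ref{cor:local}(i) makes the maps $\pi_n$ equicontinuous in probability. So the spaces in Theorem~\ref{thm:main} are tight. Their subsequential limits are not single points, and the limiting measures have full support by Corollary~\ref{cor:local}(ii).

We will also need that, around every point, most scales are typical.

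\begin{lem}\label{lem:scales}
There are $\eps_0,M>0$ such that the following holds. Let $L\ge7$ and $r_k=2^{-k}n$, with $n$ large. For $k\in[L,2L)$, let $G_k$ be an event determined by $A(0;r_k,64r_k)$ with $\P[G_k]\ge1-\eps_0$. With probability at least $1-2\cdot100^{-L}$, all but $L/10$ of these $k$ satisfy
\[
G_k\quad\text{and}\quad Z(0,2r_k)+Z(0,64r_k)\le Ma_{r_k}.
\]
\end{lem}
\begin{proof}
Within a residue class of indices modulo $8$, the annuli are separated as in (P2). So $L/20$ of the $G_k$ fail with probability at most $2^L(C\eps_0)^{L/160}$. This is at most $100^{-L}$ for small $\eps_0$.

For $L-6\le j<2L$, let $V_j$ be the sum of $Z^+(w,r_j/16)$ over $w\in(r_j/16)\Z^2\cap A(0;r_j/2,r_j)$. Let $V_{2L}=Z^+(0,2r_{2L})$. By Lemma~\ref{lem:chain}, $Z(0,r_k)\le\sum_{j\ge k}V_j$. Let $m_j$ be the number of integers $i\ge0$ with $V_j>M'2^{\eta i/2}a_{r_j}$. By \eqref{eq:doubling}, at most $\sum_jm_j$ indices $k\in[L-6,2L)$ have $Z(0,r_k)>CM'a_{r_k}$.

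The variables $V_j/a_{r_j}$ have bounded moments of every order. So for any $b$ we can choose $M'$ with $\E e^{8bm_j}\le2$. H\"older's inequality over the residue classes and (P2) give $\E e^{b\sum m_j}\le C^L$, with $C$ independent of $b$. For large $b$, this yields $\P[\sum m_j>L/40]\le100^{-L}$.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

From now on we assume $(\mathrm L_q)$. Take two copies of our coupling that are conditionally independent given $\Gamma$, and a sequence of mesh sizes tending to $0$ in each. We denote the rescaled configurations by $\omega_n$ and $\wt\omega_n$. Their meshes need not be related. Lengths are now macroscopic, and energies and distances in each configuration are divided by its own constant $\fq$. Changing the rescaling by a factor $1+o(1)$, we may assume that each dyadic point is eventually a lattice point.

We will use countably many bounded sequences and tight random variables, including indicators of events. By passing to a subsequence and applying Skorokhod's theorem, we assume that they all converge almost surely. An event that has probability at least $1-\eps$ for all large $n$ then holds, with probability at least $1-\eps$, for all large $n$ simultaneously. For dyadic $r$, let $a(r),\wt a(r)\in(0,\infty)$ be the limits of the normalized quantiles at macroscopic scale $r$.

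In particular, Proposition~\ref{prop:touch} with $H_s=\cB$ and Corollary~\ref{cor:local} hold almost surely in every dyadic box, for some random $\delta>0$ and all large $n$. By \eqref{eq:equi} and (P3), the following also hold almost surely on compact sets, in both configurations.
\begin{itemize}
\item[(A1)] Vertices joined by a path of diameter $o(1)$ are joined, in an $o(1)$-neighborhood, by a unit flow of energy $o(1)$.
\item[(A2)] For each $\eps$ there is $\delta$ such that, for large $n$, no annulus $A(x;\delta,\eps)$ has six alternating arms.
\end{itemize}

\subsection{Matching the two configurations}
The next lemma plays the role of the path metric convergence in \cite[Section~4]{DMMY}.

\begin{lem}\label{lem:partners}
Almost surely there are $\eps_n\to0$ and relations between vertices of $\omega_n$ and $\wt\omega_n$ with the following properties. Related vertices are called \emph{partners}, and are within distance $\eps_n$ of each other.
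\begin{itemize}
\item[(i)] Each vertex in $B(0,1/\eps_n)$ whose cluster has diameter at least $\eps_n$ has a partner.
\item[(ii)] If $u,v$ are joined by an open path $\gamma\subset B(0,1/\eps_n)$, then any partners of $u,v$ are connected in the $\eps_n$-neighborhood of $\gamma$.
\end{itemize}
Both properties hold in both directions. For each $\ell$ and large $n$, the relation matches $\cC^\ell_n$ with $\wt\cC^\ell_n$. The dual configurations admit relations with the same properties.
\end{lem}
\begin{proof}
By a diagonal argument, it suffices to work in a fixed box with errors $C\eps$, for fixed $\eps$. Write $\ell_n,\wt\ell_n$ for the loops matched with $\ell\in\Gamma$. Relate $v$ to $\wt v$ if, for some anchor $\ell$ of diameter in $[\delta,\eps]$, they are joined to the rims of $\ell_n$ and $\wt\ell_n$ by paths of diameter at most $\eps$. For small $\delta$, (i) follows from Corollary~\ref{cor:local}(ii). The clusters are matched correctly because nesting is preserved.

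For (ii), suppose that the rims of distinct anchors $\ell_n,\ell_n'$ are joined by an open path. Fix points $y,y'$ in the interiors of $\ell,\ell'$. Let $\sigma$ be a curve from $y$ to $y'$ that goes from $y$ to the first rim inside $\ell_n$, follows open edges to the second rim, and ends inside $\ell'_n$. It avoids every loop of $\omega_n$ other than the two anchors and the loops inside them. Let $O$ be a polygonal neighborhood of $\sigma$ whose boundary is at distance between $2\eps$ and $3\eps$ from $\sigma$.

Remove from $O$ all loops of $\wt\omega_n$ other than $\wt\ell_n,\wt\ell'_n$ and the loops inside them. If the two rims of $\wt\omega_n$ are not connected in $O$, the component of $y$ does not contain $y'$. Its boundary in $O$ consists of whole loops and of arcs ending on $\partial O$. One of these pieces has odd intersection number with $\sigma$.

This piece stays at a fixed positive distance from $y$ and $y'$. Its diameter is bounded below, since it reaches $\partial O$ or surrounds one of these points. For large $n$, the straight-line homotopy to the matching piece of $\omega_n$ therefore preserves the intersection number modulo $2$. But nesting is preserved, so the matching piece avoids $\sigma$. This contradiction proves (ii).
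\end{proof}

\begin{lem}\label{lem:transfer}
Fix dyadic $z,s,\rho$ with $\rho\ge1000s$, and $\tau<\tau'$. Almost surely, the following hold for large $n$, and also with the configurations exchanged.
\begin{itemize}
\item[(i)] If $\cB^\tau(z,s)$ holds in $\omega_n$, then $\cB^{\tau'}(z,s)$ holds in $\wt\omega_n$. For each gate in $\omega_n$, the partners of its endpoints are joined by paths of diameter $o(1)$ to a gate in $\wt\omega_n$.
\item[(ii)] Four alternating arms across $A(z;20s,\rho/2)$ in $\omega_n$ imply four alternating arms across $A(z;40s,\rho/4)$ in $\wt\omega_n$.
\end{itemize}
\end{lem}
\begin{proof}
Conditions (B1)--(B3) transfer by Lemma~\ref{lem:partners}. A gate $e$ has dual arms to the top and bottom of its rectangle. These give dual paths of $\wt\omega_n$ that end within $o(1)$ of $e$. In any small dyadic box around $e$, they lie in the same dual cluster or in a close pair, and a close pair has a contact by Proposition~\ref{prop:touch}. So there is a dual vertical crossing with at most one defect, located in this box. By (B1) it does have a defect $\wt e$.

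The gate $\wt e$ has four alternating arms to a macroscopic distance. A partner of an endpoint of $e$ is within $o(1)$ of $\wt e$, and has a macroscopic open arm. By (A2), this arm is connected to one of the two open arms of $\wt e$ within distance $o(1)$. This proves (i).

For (ii), transfer two open arms that are disconnected in the larger annulus. If the resulting arms were connected in the smaller annulus, transferring this connection back would give a contradiction.
\end{proof}

By (ii) and quasi-multiplicativity, the quantities $N(s,\rho)$ of the two configurations are comparable for large $n$, with a constant independent of $s$ and $\rho$.

\subsection{Comparability}
Call $\lambda>0$ \emph{admissible} if the following holds for every $m$, every $\eps>0$, every compact $K$, every bounded open $O\supset K$, and all large $n$. Let $\theta$ be any flow in $\omega_n\cap K$ with at most $m$ sources, each of strength at most $1$, and let a partner of each source be given. Then there is a flow $\wt\theta$ in $\wt\omega_n\cap O$, whose divergence is that of $\theta$ moved to the partners, such that
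\[
\wt\cE(\wt\theta)\le\lambda\cE(\theta)+\eps.
\]
It suffices to check this for acyclic $\theta$. Let $\lambda^*$ be the infimum of the admissible numbers. It is a priori random. Define $\wt\lambda^*$ by exchanging the configurations. Since limiting clusters have positive and finite diameter, both numbers are positive, and
\begin{equation}\label{eq:product}
\lambda^*\wt\lambda^*\ge1.
\end{equation}

\begin{lem}\label{lem:cover}
There is an absolute constant $M_0$ such that the following holds. Fix $K\subset O$ as above and $\eps>0$, and let $L$ be large. Let $\nu$ be a finite non-zero measure on $O$ with $\nu\ge\eps\nu(O)\Leb$. Suppose that each $x\in4^{-L}\Z^2\cap O$ has at least $L/5$ radii $r=2^{-k}$, $k\in[L,2L)$, that are declared good. Then there are good pairs $(x_j,r_j)$ such that the boxes $B(x_j,5r_j)$ are disjoint, the boxes $B(x_j,16r_j)$ cover $K$, and
\[
B(x_j,128r_j)\subset O,\qquad \nu(B(x_j,128r_j))\le M_0\,\nu(B(x_j,r_j)).
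\]
\end{lem}
\begin{proof}
Let $x$ be a grid point within $4^{-L}$ of $K$. The product over $k$ of the ratios $\nu(B(x,128r))/\nu(B(x,r))$ telescopes, and is at most $(16^L/\eps)^7$. So fewer than $L/5$ of the ratios exceed $M_0$, if $M_0$ is a large constant. Choose a good radius at $x$ with ratio at most $M_0$. Then select disjoint boxes $B(x,5r)$ greedily, in order of decreasing radius.
\end{proof}

Let $\lambda_L$ be a median of the deterministic ratios $\wt a(2^{-k})/a(2^{-k})$, $k\in[L,2L)$.

\begin{prop}\label{prop:comparable}
The sequence $\lambda_L$ is bounded away from $0$ and $\infty$. Almost surely, $\lambda^*$ and $\wt\lambda^*$ are finite.
\end{prop}
\begin{proof}
Declare $(x,r)$ good if $\wt a(r)\le\lambda_La(r)$, if $\wt Z(x,64r)\le M\wt a(r)$, and if the distance across $A(x;16r,32r)$ in $\omega_n$ is at least $a(r)/M$. There are at most $C16^L$ grid points in $O$. So for large $M$, Corollary~\ref{cor:local}(i), Lemma~\ref{lem:scales} and Borel--Cantelli give the hypothesis of Lemma~\ref{lem:cover}, for all large $L$ and then all large $n$.

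Let $f$ be a function on $\wt\omega_n\cap O$ with $\|\nabla f\|_*\le1$. Let $\nu$ be normalized Lebesgue measure on $O$, plus, if $p=2$, a mass $\|\1_e\nabla f\|_*^2$ on each edge $e$. Take the boxes of Lemma~\ref{lem:cover}. Let $w_j$ be the largest oscillation of $f$ on a cluster of $B(x_j,64r_j)$. By \eqref{eq:duality},
\[
w_j\le(M\wt a(r_j))^{1/p}\,\|\1_{B(x_j,128r_j)}\nabla f\|_*.
\]
Duality also gives a function $g_j\ge0$ on the edges of $\omega_n$, with $\|g_j\|_*\le(M/a(r_j))^{1/p}$, whose sum along each open crossing of $A(x_j;16r_j,32r_j)$ is at least $1$. Put $g=\max_jw_jg_j$. For $p=1$ we have $\|g\|_*\le M^2\lambda_L$. For $p=2$,
\[
\|g\|_*^2\le M^2\lambda_L\sum_j\nu(B(x_j,128r_j))\le2M_0M^2\lambda_L.
\]

Let $\gamma$ be a simple path in $\omega_n\cap K$ between sources $u,v$. Cut it into consecutive pieces, each starting in some $B(x_j,16r_j)$ and stopping on $\partial B(x_j,32r_j)$. The last piece may stop earlier. By Lemma~\ref{lem:partners}, partners of the ends of a piece are connected in $B(x_j,64r_j)$. Therefore
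\[
|f(\wt u)-f(\wt v)|\le\sum_{e\in\gamma}g(e)+\max_jw_j.
\]
Sum this over a path decomposition of $\theta$, and apply \eqref{eq:duality} in $\wt\omega_n\cap O$. We obtain a flow with the required divergence and
\[
\|\wt\theta\|\le(C\lambda_L)^{1/p}\|\theta\|+Cm\,\wt a(2^{-L})^{1/p}.
\]
The last term tends to $0$ as $L\to\infty$. Hence $\lambda^*\le C\liminf\lambda_L$, and by symmetry $\wt\lambda^*\le C\liminf\lambda_L^{-1}$. Since $\lambda^*$ and $\wt\lambda^*$ are positive, both claims follow.
\end{proof}

\subsection{Equality of the constants}

\begin{prop}\label{prop:equal}
Almost surely $\lambda^*\wt\lambda^*=1$, and $\lambda^*$ is deterministic.
\end{prop}
\begin{proof}
Fix $\chi>0$.

\textbf{Step 1:} \emph{Choice of thresholds.}
Let $\delta$ be given by Proposition~\ref{prop:cut} for $u=c_0$ and the error probability $\eps_0$ of Lemma~\ref{lem:scales}. Let $\zeta\le c_0$ be small, to be chosen in Step 2 in terms of $\delta$ and $\eps_0$. Fix $0=\tau_1<\tau_2<\dots<1/4$. For a dyadic scale $s$, put
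\[
t_i=\max\{t:\P[W^{\tau_i}(0,s)\ge t]\ge\zeta^i\},
\]
and define $\wt t_i$ in the same way for $\wt\omega_n$. These sequences are non-decreasing in $i$. By Proposition~\ref{prop:moments}, for large $n$,
\[
a(s)/2\le t_i\le C_\alpha\zeta^{-i/\alpha}a(s),
\]
and likewise for $\wt t_i$. Choose $\alpha$ with $\zeta^{-2/\alpha}<1+\chi$. Then $t_i\wt t_i$ cannot grow by a factor $1+\chi$ at every step. So there is $i_0$, independent of $s$ and $n$, and an index $i\le i_0$ such that
\begin{equation}\label{eq:flat}
t_{i+1}\le(1+\chi)t_i\quad\text{and}\quad\wt t_{i+1}\le(1+\chi)\wt t_i.
\end{equation}

For each dyadic $r$ we use $s=r/R$. Here $R$ is a fixed power of $2$, so large that Proposition~\ref{prop:count} applies with $u=\zeta^{i_0}$ between $s$ and every scale $\rho\ge\delta r$. Along our subsequence we may assume that $i=i(r)$ does not depend on $n$, and that $\wt t_i/t_i$ converges to a deterministic number $h(r)$.

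We have $h(r)\asymp\wt a(r)/a(r)$. By Proposition~\ref{prop:comparable}, medians of $h(2^{-k})$, $k\in[L,2L)$, converge along some sequence of $L$ to a number $\bar\lambda\in(0,\infty)$. We restrict to these $L$, and put $\lambda'=(1+\chi)^3\bar\lambda$.

\textbf{Step 2:} \emph{Favorable links.}
Call a bead of $\omega_n$ at scale $s$ \emph{long} if $W^{\tau_i}\ge t_i$. For dyadic $\rho\in[\delta r,r/100]$, let $H_\rho$ be the event that $\cB(0,\rho)$ holds with at least $c_0\zeta^iN(s,\rho)$ long links. By Proposition~\ref{prop:count}, $\P[H_\rho]\ge c_0$. Let $G(x,r)$ be the event of Proposition~\ref{prop:cut} for these $H_\rho$, translated to $x$. It has probability at least $1-\eps_0$.

Let $T_\rho$ count the points $z\in(x+s\Z^2)\cap A(x;1.1r,1.9r)$ at which $\wt\omega_n$ has four alternating arms across $A(z;40s,\rho/4)$ and $\wt W^{\tau_{i+1}}(z,s)>\wt t_{i+1}$. By (P2) and the comparability of $N$ in the two configurations,
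\[
\E T_\rho\le C\delta^{-2}\zeta^{i+1}N(s,\rho).
\]
Let $\wt G(x,r)$ be the event that $T_\rho<c_0\zeta^iN(s,\rho)$ for all these $\rho$. It fails with probability at most $C\zeta\delta^{-2}\log(1/\delta)$. We choose $\zeta$ so that this is at most $\eps_0$.

Declare $(x,r)$ good if $G(x,r)$ and $\wt G(x,r)$ hold, $Z(x,2r)\le2Ma(r)$, and $h(r)\le(1+\chi)\bar\lambda$. Applying Lemma~\ref{lem:scales} to each configuration separately gives the hypothesis of Lemma~\ref{lem:cover}, for large $L$ and then large $n$.

Suppose that $(x,r)$ is good. By Lemma~\ref{lem:transfer}, each long link of an $H_\rho$-bead is also a bead of $\wt\omega_n$, with four arms. There are more long links than $T_\rho$. By \eqref{eq:flat}, one of them therefore satisfies
\begin{equation}\label{eq:favorable}
\wt W^{\tau_{i+1}}\le(1+\chi)\wt t_i\le\lambda'W^{\tau_i}\quad\text{and}\quad W^{\tau_i}\ge ca(r).
\end{equation}
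Choose one such \emph{favorable} link in each $H_\rho$-bead, and a pair of its gates attaining $W^{\tau_i}$. The number of chosen links is bounded, and every simple open crossing of $A(x;r,2r)$ traverses one of them.

\textbf{Step 3:} \emph{A local alternative.}
Suppose that $\lambda^*>\lambda'$, and let $\lambda>\lambda^*$. Fix $m$, $K$ and $O$ as in the definition of admissibility. Let $\theta$ be an acyclic flow as in that definition, with energy $E>0$. Then $|\theta|\le m$. Let $\nu$ be its energy measure plus $\eps E\Leb|_O$, with $\eps$ small. Take the boxes of Lemma~\ref{lem:cover} and put $\nu_j=\nu(B(x_j,r_j))$. Then
\begin{equation}\label{eq:mass}
\sum_j\nu_j\ge E/M_0.
\end{equation}

Delete the chosen gates around $x_j$, and let $U_j$ be the union of the clusters that then meet $B(x_j,r_j)$. It lies in $B(x_j,2r_j)$. Let $\theta_j$ be the restriction of $\theta$ to $U_j$, and let $J_j$ be the largest flux through a chosen gate. The divergence of $\theta_j$ sums to zero on each component of $U_j$. It is supported on endpoints of gates and on sources of $\theta$. By the bound on $Z(x_j,2r_j)$, there is a flow $\theta_j'$ in $B(x_j,4r_j)$ with the same divergence and
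\begin{equation}\label{eq:local}
\cE(\theta'_j)\le Ca(r_j)\big(J_j+m\1_{\{B(x_j,2r_j)\text{ contains a source}\}}\big)^p.
\end{equation}
Choose $c_1>0$ with $c_1+2\sqrt{c_1M_0}\le1/2$. There are three cases.
\begin{itemize}
\item[(a)] $\cE(\theta'_j)\le c_1\nu_j$. Replace $\theta_j$ by $\theta'_j$. The energy of $\theta$ in $B(x_j,4r_j)$ is at most $M_0\nu_j$. So this lowers the energy by at least $\nu_j/2-\eps E\Leb(B(x_j,r_j))$.
\item[(b)] Case (a) fails and $B(x_j,2r_j)$ contains no source. Select a favorable link $(z_j,s_j)$ with flux $J_j$, and let $W_j$ be its length $W^{\tau_i}$. By \eqref{eq:favorable} and \eqref{eq:local}, $W_jJ_j^p\ge c\nu_j$.
\item[(c)] Case (a) fails and the box contains a source. There are at most $m$ such boxes, and $\nu_j\le Cm^pa(2^{-L})$ for each.
\end{itemize}

\textbf{Step 4:} \emph{Transferring the flow.}
Make all the replacements in (a), which take place in disjoint boxes. For each link selected in (b), set the flow to zero on its two gates and inside its shield. The resulting flow $\theta^\circ$ has additional sources at the outer endpoints of these gates. It avoids the boxes $B(z_j,4s_j)$, and
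\[
\cE(\theta^\circ)\le E-\tfrac12\sum_{(a)}\nu_j-\sum_{(b)}W_jJ_j^p+\eps E\Leb(O).
\]
For fixed $L$ there are finitely many possible families of boxes and links. So we may apply the admissibility of $\lambda$ to $\theta^\circ/m$, with the open set $O\setminus\bigcup_{(b)}B(z_j,3s_j)$.

By Lemma~\ref{lem:transfer}(i) and (A1), we can move the additional sources of the resulting flow to the outer endpoints of gates of $\wt\omega_n$. This changes its norm by $o(1)$. The flow now avoids $B(z_j,3s_j)$ and has no source inside the corresponding shield of $\wt\omega_n$. It therefore vanishes on the two gates, and we may set it to zero inside the shield.

Finally, send flux $J_j$ optimally through the body of this bead of $\wt\omega_n$, so as to cancel the additional sources. By \eqref{eq:favorable}, this adds at most $\lambda'W_jJ_j^p$ to the energy. We obtain a flow $\wt\theta$ in $O$ with the required divergence. By \eqref{eq:mass},
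\[
\wt\cE(\wt\theta)\le\big(\lambda-c(\lambda-\lambda')+\lambda\eps\Leb(O)+o(1)\big)E+C\lambda m^{p+1}a(2^{-L})+o(1),
\]
where $c>0$ does not depend on $\lambda,m,K,O,\eps$ or $L$. Taking $\eps$ small and $L$ large shows that $\lambda-c(\lambda-\lambda')/2$ is admissible. For $\lambda$ close to $\lambda^*$, this number is less than $\lambda^*$, a contradiction.

Thus $\lambda^*\le(1+\chi)^3\bar\lambda$. Since \eqref{eq:flat} is symmetric, we also have $\wt\lambda^*\le(1+\chi)^3/\bar\lambda$. The number $\bar\lambda$ is deterministic, so \eqref{eq:product} gives the result as $\chi\to0$.
\end{proof}

Applying admissibility to unit flows, we get
\begin{equation}\label{eq:same}
\wt d_n(\wt u,\wt v)=\lambda^*d_n(u,v)+o(1),
\end{equation}
uniformly over $u,v\in\cC^\ell_n$ and their partners.

It remains to determine $\lambda^*$. Let $\Delta$ be the largest limiting diameter of a cluster whose loop lies in $[-1,1]^2$. By translation invariance, almost surely no loop has an extreme coordinate equal to $\pm1$. Small clusters are negligible by \eqref{eq:equi}, and Proposition~\ref{prop:moments} gives uniform integrability. The definition of $\fq_n$ therefore gives $\E\Delta=\E\wt\Delta=1$. Hence $\lambda^*=1$.

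\section{Measure convergence}\label{sec:measure}

We follow the $L^2$ argument of \cite{GPS}. Fix a box $B=B(w,\rho)$ with dyadic center, and a dyadic square $b\subset B(w,\rho/2)$. Let $M_n$ give mass $1/\fm_n$ to each vertex connected to $\partial B$. Tile $b$ by dyadic squares $B(x,\eps)$, fix $\eps'\in(2\eps,3\eps)$, and let $I_x$ indicate that $B(x,\eps')$ is connected to $\partial B$.

\begin{lem}\label{lem:lln}
There are deterministic numbers $\sigma=\sigma(n,\eps,\eps')$, independent of $b$ and $B$, such that
\[
\lim_{\eps\to0}\limsup_{n\to\infty}\Big\|M_n(b)-\sigma\sum_xI_x\Big\|_2=0.
\]
\end{lem}
\begin{proof}
Let $m_x=M_n(B(x,\eps))$. For a circuit $\gamma$ surrounding $B(x,\sqrt\eps)$, let $\P_\gamma$ be the wired measure inside $\gamma$, conditioned on $B(x,\eps')$ being connected to $\gamma$. Under $\P_\gamma$ we define $m_x$ by connection to $\gamma$. By (P2) and (P3),
\[
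\E_\gamma m_x\asymp(\E_\gamma m_x^2)^{1/2}\asymp\eps^2/\pi_1(\eps n,n).
\]

Given any set of revealed edges, the conditioning in $\P_\gamma$ is still increasing. We can therefore couple $\P_\gamma$ and $\P_{\gamma'}$ edge by edge so that both dominate the free measure on $B(x,\sqrt\eps)$. Reveal this box from the outside, following the dual cluster of the boundary in the free configuration. With probability $1-O(\eps^c)$, the exploration stops at an open circuit around $B(x,\eps')$. This circuit is open in all three configurations, and the two conditioned laws agree inside it. By Cauchy--Schwarz, $\E_\gamma m_x=(1+o(1))\sigma$ as $\eps\to0$, uniformly in $\gamma$, for some $\sigma$.

Put $Y_x=m_x-\sigma I_x$. By (P2), (P3) and \eqref{eq:onearm},
\[
U_{xy}:=\E[(m_x+\sigma I_x)(m_y+\sigma I_y)]\le C\eps^4/(|x-y|\vee\eps).
\]
So $\sum U_{xy}$ is bounded, and the pairs with $|x-y|\le4\eps^{1/4}$ contribute $o(1)$.

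For any other pair, condition on the outermost open circuit in $A(x;\sqrt\eps,\eps^{1/4})$ and on its exterior. This determines $Y_y$, and the conditional mean of $Y_x$ is $o(1)$ times that of $\sigma I_x$. The absence of such a circuit is a decreasing event of probability $o(1)$, so by FKG it contributes $o(1)U_{xy}$. Thus $|\E Y_xY_y|\le o(1)U_{xy}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We remain in the setting of Section~\ref{sec:unique}. By \eqref{eq:same}, the two sequences have the same limit $(\cX^\ell,d,\pi)$. It carries limiting measures $\mu$ and $\wt\mu$.

By Lemma~\ref{lem:partners}, if $I_x=1$ in one configuration, then it does in the other for any larger $\eps'$ and smaller $\rho$. The limiting probabilities of these events are monotone in both radii, hence continuous almost everywhere. So we may fix arbitrarily small radii for which the indicators of the two configurations agree with probability tending to $1$. Lemma~\ref{lem:lln} then shows that the limits $M,\wt M$ of the measures $M_n,\wt M_n$ satisfy $\wt M=cM$ in $B(w,\rho/2)$. The constant $c$ is deterministic and does not depend on the box.

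Let $2\rho<\diam\ell$, and let $F\subset\cX^\ell$ be closed with $\pi(F)$ in the interior of $B(w,\rho/2)$. We claim that $\mu(F)=M(\pi(F))$. The inequality $\le$ is clear. Conversely, consider a vertex $v$ counted by $M_n$ that is within Euclidean distance $\eps$ of a vertex $u\in\cC_n^\ell$. Then $u$ and $v$ are connected within $B(v,h)$, unless a dual path crosses $A(v;\eps,h)$. By FKG, the expected mass of these exceptional vertices is at most $C(\eps/h)^c$. Let $n\to\infty$, then $\eps\to0$, then $h\to0$. The claim follows from (A1).

Hence $\wt\mu=c\mu$ on all clusters. By \eqref{eq:volume} and the definition of $\fm_n$, we get $c=1$ in the same way as for $\lambda^*$.

We have shown that, for any two sequences of meshes, the distance between the two conditionally independent copies tends to $0$ in probability along a subsequence. So the original sequence is Cauchy in probability. Its limit agrees with a conditionally independent copy of itself, and is therefore determined by $(\Gamma,\ell)$. The remaining properties were proved in Section~\ref{sec:tight}.
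\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Take finitely many distinct points of $\cX^\ell$ and vertices converging to them. In the trace of the network on these vertices, each conductance is at most the inverse of the corresponding resistance. The conductances thus have subsequential limits, which realize $d$ on these points. So $d$ is a resistance metric in the sense of \cite{Kig}.

The walk $X^n$ is the process associated with $(\cC^\ell_n,d_n,\mu_n)$, and Croydon's theorem applies. The jumps of $X^n$ have length at most $1/\fq_n^\res\to0$. Hence $X$ is continuous and the convergence holds for the local uniform topology.
\end{proof}

\section{Distance and resistance exponents}\label{sec:exponents}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Apply the argument at the end of Section~\ref{sec:unique} to the square $[-\lambda,\lambda]^2$. With Theorem~\ref{thm:main}, it shows that $\fq_{\lambda n}/\fq_n$ converges to a positive finite limit. This limit is monotone and multiplicative in $\lambda$, so it equals $\lambda^\beta$. By \eqref{eq:doubling}, $\beta\ge\eta$. Since $\fq_n$ is monotone, $\fq_n=n^{\beta+o(1)}$.

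On $\{S_n<\infty\}$ we have $S_n\le Z(0,n)$. By Proposition~\ref{prop:moments}, $\P[n^{\beta+\eps}<S_n<\infty]$ therefore decays faster than any power of $n$.

For the lower bound we may assume $\eps<\beta$. Consider the annuli $A(0;r,2r)$ with $r=8^{-k}n\ge n^{1-\eps/(2\beta)}$ and $k\ge1$. There are at least $c\log n$ of them, and $S_n$ is at least the distance across each. For any $\eps'>0$ and large $n$, Corollary~\ref{cor:local}(i) shows that each of these distances is below $n^{\beta-\eps}$ with probability at most $\eps'$. By (P2),
\[
\P[S_n<n^{\beta-\eps}]\le(C\eps')^{c\log n}.
\]
This also decays faster than any power, as $\eps'$ is arbitrary. Dividing by $\P[S_n<\infty]\ge c/n$ completes the proof.
\end{proof}

\end{document}
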